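# Beyond the Seiberg bounds: the analytic structure of boundary Liouville correlation functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every correlation function of boundary Liouville conformal field theory in the disk is an explicit product of Barnes double Gamma functions times an entire function of the weights and of the boundary parameters. This holds for all $\gamma\in(0,2)$ and for any number of bulk and boundary insertions allowed by the Seiberg bounds. The extended Seiberg bounds, among them the moment threshold $2/\gamma^2$ of boundary Gaussian multiplicative chaos, appear as the first hyperplanes in a lattice of poles. Global continuation was previously known in the disk only for the structure constants, through their exact formulas. The proof extends Teschner's shift equations to all correlation functions, with differential operators of infinite order as coefficients.

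## 1. Introduction

### 1.1. Motivations and backgrounds

Huang, Rhodes and Vargas [HRV] constructed Liouville conformal field theory in the disk from Gaussian multiplicative chaos, following the construction on the sphere in [DKRV]. The weights must be real and obey the Seiberg bounds, and the boundary cosmological constants must have nonnegative real part. Without boundary potential, the correlation functions are moments of a chaos measure whose density blows up along the boundary. Huang [H23] proved that this measure has a moment of order $p$ exactly when $p<2/\gamma^2$. This determines how far the moment formula can be pushed.

In the physics literature these thresholds are not the edge of the theory. Correlation functions are treated as meromorphic functions of all the weights [T01], and of a parameter that uniformizes the boundary cosmological constant [FZZ, PT, T03]. One wants to know whether the probabilistic correlation functions have such a continuation, and where its poles can lie. We answer both questions for the disk.

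### 1.2. Seiberg bounds and analytic continuation

On the sphere, analyticity near the real axis is proved in [KRV], and in a pencil-shaped region in [H18]. The states attached to bulk insertions are entire in the weight [BGKRV]. This continues correlation functions on closed surfaces into a region that is still limited by the global Seiberg bound [BGKRX].

In the disk, the structure constants have been computed [RZ, ARS, ARSZ], and their continuation can be read from the formulas. For general correlation functions, Cerclé [C] goes a bounded distance past the Seiberg bounds. Guillarmou, Rhodes and Wu [GRW] recently proved the boundary conformal bootstrap, under the restriction $\gamma<\sqrt2$ when the bulk potential is present. To our knowledge, no global continuation was known for a disk correlation function that depends on moduli. Our argument uses neither the exact formulas nor the bootstrap.

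### 1.3. Main results

We work in the upper half-plane $\mathbb H$, with bulk cosmological constant $1$, and put
$$b=\gamma/2\in(0,1),\qquad Q=b+b^{-1}.$$
A *system* consists of $N$ bulk points $z_k$ and $M$ boundary points $x_1<\dots<x_M$, with $n:=2N+M\ge3$. For smaller $n$ the Seiberg bounds cannot hold.

Each insertion $p$ carries a *charge* $a_p$. This is half the usual weight $\alpha$ or $\beta$ in $e^{\alpha\phi(z)}$ or $e^{\beta\phi(x)/2}$. We set $\nu_p=2$ in the bulk and $\nu_p=1$ on the boundary.

The arc from $x_j$ to $x_{j+1}$ carries a *label* $\sigma_j$, with indices modulo $M$. If $M=0$ there is a single label. An arc with label $\sigma$ has cosmological constant
$$\mu(\sigma)=\frac{\cos(2\pi b\sigma)}{\sqrt{\sin\pi b^2}}.$$
Write $\lambda=(a,\sigma)$ for all the parameters. The correlation function $Z(\lambda)$, recalled in (4), is defined for real charges with
$$a_p<Q/2,\qquad s:=\sum_p\nu_pa_p-Q>0,\qquad |\operatorname{Re}\sigma_j|<\frac1{4b}.\tag{1}$$

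Put $a^+=a$ and $a^-=Q-a$. For $\epsilon\in\{\pm\}^{N+M}$ let
$$s^\epsilon=\sum_p\nu_pa_p^{\epsilon_p}-Q .$$
The double Gamma function $\Gamma_b$ has no zeros. Its poles are real, and its pole at $c$ has order
$$m(c)=\#\{(k,k')\in\mathbb N^2:\ c=-kb-k'/b\},\qquad \mathbb N=\{0,1,\dots\}.$$

**Theorem 1** (Analytic structure of boundary Liouville correlation functions). *Let $\gamma\in(0,2)$ and $2N+M\ge3$. Then*
$$Z(\lambda)=\widehat Z(\lambda)\ \prod_{\epsilon\in\{\pm\}^{N+M}}\Gamma_b(s^\epsilon)\ \prod_{j=1}^M\prod_{\pm,\pm}\Gamma_b(Q-a_j\pm\sigma_{j-1}\pm\sigma_j),\tag{2}$$
*where $a_j$ is the charge at $x_j$, and $\widehat Z$ extends to an entire function of all the charges and labels. The extension is jointly analytic in $\lambda$ and in the positions of the insertions.*

In particular, the local Seiberg bound of a bulk insertion produces no pole by itself. Without boundary insertions, $Z$ is an entire function of $\sigma$.

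**Remark 2** (The extended Seiberg bounds). The boundary potential vanishes when all labels equal $1/(4b)$. Then $Z$ is an explicit factor times a moment of order $-s/\gamma$ of the bulk chaos, so Theorem 1 continues this moment to all complex weights. The hyperplane $s=-1/b$ corresponds to the order $2/\gamma^2$, the threshold of [H23]. The hyperplanes $s^\epsilon=0$ with exactly one minus sign correspond to the orders $\frac2\gamma(Q-\alpha)$ and $\frac1\gamma(Q-\beta)$, the other extended Seiberg bounds.

**Remark 3.** Formula (2) confines the poles and bounds their orders. We do not prove that every one of them is present for every $(N,M)$, and we do not treat other topologies.

## 2. Mathematical background

### 2.1. Correlation functions

Let $X$ be the Neumann free field on $\mathbb H$ with covariance
$$-\ln|y-y'||y-\bar y'|+2\ln|y|_++2\ln|y'|_+,\qquad |y|_+=\max(|y|,1).$$
Its area and length measures, defined with circle and semicircle averages, are
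$$A=\lim_{\delta\to0}\delta^{2b^2}e^{2bX_\delta}d^2y,\qquad L=\lim_{\delta\to0}\delta^{b^2}e^{bX_\delta}dy .$$
In the unit half-disk the kernel is exactly scaling, and $A$ is a constant multiple of the hyperbolic chaos of [H23].

Let $w_1,\dots,w_n$ list the points $z_k,\bar z_k,x_j$. The points $z_k$ and $\bar z_k$ carry the same charge. Let $\mu_\partial$ be the function equal to $\mu(\sigma_j)$ on the $j$-th arc, and put
$$K=\prod_{i<i'}|w_i-w_{i'}|^{-2a_ia_{i'}},\qquad F(y)=|y|_+^{2bs}\prod_i|y-w_i|^{-2ba_i},$$
$$dV=e^{2bc}F^2\,dA+e^{bc}\mu_\partial F\,dL .\tag{3}$$
We write $V(g)=\int g\,dV$, $V(S)$ for the mass of a set, and $V$ for the total mass. Then
$$Z=K\langle1\rangle,\qquad \langle\,\cdot\,\rangle=\int_{\mathbb R}e^{sc}\,\mathbb E[\,\cdot\ e^{-V}]\,dc .\tag{4}$$

We use three standard properties [HRV, ARSZ].

- An insertion of charge $0$ can be deleted. On the boundary, this requires equal labels on its two sides.
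- For a Möbius map $g$ of $\mathbb H$, one has $Z(w)=\prod_i|g'(w_i)|^{\Delta_i}Z(gw)$, where $\Delta_i=a_i(Q-a_i)$. This remains true if the potential is multiplied by a cutoff transported by $g$.
- By Girsanov's theorem, $K\langle V(dy)\rangle$ equals $Z^{y}d^2y$ in the bulk and $\mu_\partial Z^{y}dy$ on the boundary. Here $Z^y$ has one more insertion, of charge $b$, at $y$.

### 2.2. Moment bounds and scaling

Put
$$\theta(a)=b(Q-2a),\qquad \zeta_a(q)=\theta(a)q-b^2q^2 .$$
Consider an insertion of real charge $a$ at a point $y_0$ of the unit disk. For a set $S$ near $y_0$, define
$$\|S\|=\int_SF^2dA\quad(y_0\in\mathbb H),\qquad \|S\|=\Big(\int_SF^2dA\Big)^{1/2}+\int_SF\,dL\quad(y_0\in\mathbb R).$$

**Lemma 4.** *Let $0<q<b^{-2}$ and $S_r=\{r/3<|y-y_0|\le r\}$. For small $r$,*
$$\mathbb E\|S_r\|^q\le Cr^{\nu\zeta_a(q)}.$$
*If $\zeta_a(q)>0$, the same bound holds for the disk of radius $r$.*

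*Proof.* At a fixed scale the moment is finite. This is classical for $L$ and for $A$ in the bulk [RV]. For $A$ near the boundary it is [H23, Theorem 1], because $q/2<2/\gamma^2$. The exponent comes from the scaling relation of the chaos. For the disk, sum over annuli. ∎

In particular the total mass has a small positive moment.

Fix a disk $D\subset\mathbb H$ without insertions. For $k>0$, the integral $\int e^{kc}e^{-V(D)/4}dc$ is a constant times a negative power of $\int_DF^2dA$, so it has moments of all orders [RV]. By Hölder's inequality, the bounds of Lemma 4 can therefore be integrated against $e^{kc}e^{-V(D)/4}dc$, with an arbitrarily small loss in the exponent. We use this without further comment.

### 2.3. The boundary BPZ equation

An insertion is *degenerate* if its charge is $-b/2$. On the boundary we also require the labels on its two sides to differ by $\pm b/2$. For a degenerate insertion at $t$, let
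$$\mathcal D=\frac1{b^2}\partial_t^2+\sum_i\Big(\frac{\partial_{w_i}}{t-w_i}+\frac{\Delta_i}{(t-w_i)^2}\Big),\tag{5}$$
where the sum runs over all the other points.

**Theorem 5** (Ang [A, Theorem 1.11]). *Let $\gamma\ne\sqrt2$. A correlation function that satisfies (1) and has a degenerate boundary insertion at $t$ is smooth and is annihilated by $\mathcal D$.*

## 3. Setup and strategy

### 3.1. Setup

From a given system we form three auxiliary correlation functions.

- $\psi(t)$ has one more degenerate insertion, at a boundary point $t$.
- $\Psi(t,t')$ has one more degenerate insertion, at a bulk point $t$, with $t'=\bar t$.
- $\Phi(t,t')$ has two more degenerate insertions, at points $t<t'$ of the same arc. The label $\sigma$ of this arc is changed to $\sigma'=\sigma\pm b/2$ between them.

The probabilistic input consists of three propositions, proved in Section 6. Put $\ell_p=Q/2-\operatorname{Re}a_p$ and
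$$\mathcal O=\Big\{\lambda:\ \ell_p>0,\ \ \operatorname{Re}s>0,\ \ |\operatorname{Re}\sigma_j|<\frac1{4b},\ \ \sum_p\frac{(\operatorname{Im}a_p)^2}{\min(\ell_p,\ell_p^2)}<b\Big\}.$$
This set is stable under shrinking the imaginary parts, and its real points form a convex set. Finite intersections of its real translates are therefore connected.

**Proposition 6.** *$Z$ extends holomorphically in $(w,\lambda)$ near every configuration and every point of $\mathcal O$, with $z_k$ and $\bar z_k$ as independent variables. For real parameters, $Z$ is jointly continuous in $\gamma$, $\lambda$ and the positions.*

**Proposition 7.** *For all $\gamma\in(0,2)$, $\mathcal D\psi=0$. The functions $\Psi$ and $\Phi$ solve the same equation in $t$ and in $t'$, the other point being counted among the $w_i$ with charge $-b/2$.*

In the next statement all parameters are real, all correlation functions satisfy (1), and only the charge that changes is displayed.

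**Proposition 8.**

*(i) Let $x$ be a boundary insertion of charge $a\in(\frac b2,\frac1{2b})$, put $\theta=\theta(a)$, and let $t=x+\delta$. Suppose the labels are $\sigma_L$ to the left of $x$, $\sigma'$ on $(x,t)$, and $\sigma'+\eta b/2$ to the right of $t$, where $\eta=\pm1$. As $\delta\downarrow0$,*
$$\psi=\delta^{ba}\big(Z(a-\tfrac b2)+C_\partial\,\delta^\theta Z(a+\tfrac b2)+o(\delta^\theta)\big),$$
$$C_\partial=\tfrac2\pi\sqrt{\sin\pi b^2}\ \Gamma(1+b^2)\Gamma(1-2ba)\Gamma(-\theta)\prod_\pm\sin\pi b(a+\eta\sigma'\pm\sigma_L).$$
*The mirror statement holds when $t$ approaches from the left.*

*(ii) Let $z$ be a bulk insertion with charge in the same interval, and let $t=z+\delta$. With $l(x)=\Gamma(x)/\Gamma(1-x)$, and for some $U$ independent of $\delta$,*
$$\Psi=\delta^{2ba}\big(Z(a-\tfrac b2)+U\delta+C_{\mathbb H}\,\delta^{2\theta}Z(a+\tfrac b2)+o(\delta^{2\theta})\big),$$
$$C_{\mathbb H}=-\pi\,l(1+b^2)\,l(1-2ba)\,l(-\theta).$$

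*(iii) Let $x$ be an interior point of an arc with label $\sigma$. Let $\{t,t'\}=\{x\pm\sqrt\tau\}$ and $\theta=1+2b^2$. The correlation function with these insertions is $\Psi$ for $\tau<0$ and $\Phi$ for $\tau>0$. As $\tau\to0^\pm$ it equals*
$$|t-t'|^{-b^2/2}\Big(U_0+U_1\tau+\big(c_\pm|\tau|^{\theta/2}+c_0\tau\ln|\tau|\big)Z+o(|\tau|^{\theta/2})\Big).$$
*Here $U_0,U_1$ depend neither on the sign of $\tau$ nor on $\sigma'$. With $I=\int_{-1}^1(1-y^2)^{b^2}dy$, the numbers $c_-$ and $c_++I\mu(\sigma')$ are constant multiples of $\mu(\sigma)$. If $\gamma\neq\sqrt2$, then $c_0=0$ and $c_+=I(\mu(\sigma)/\cos\pi b^2-\mu(\sigma'))$. If $\gamma=\sqrt2$, then $c_0=-\mu(\sigma)/2$.*

### 3.2. Local operators

Fix a configuration $w^0$. A function of $(w,\lambda)$ is *tame* on a set of parameters if, near $w^0$ and each of these parameters, it is a holomorphic function divided by a product of real affine functions of $\lambda$. Its poles lie on a locally finite family of hyperplanes.

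On a convex parameter domain, a hyperplane is not polar if the function is holomorphic at one of its points. A tame function therefore restricts to a tame function on any real affine subspace that contains a point of holomorphy.

A *local operator* is a linear map on tame germs, possibly involving the extra variables $t,t'$, with the following properties.

- It is defined at every complex $\lambda$, consistently as $\lambda$ varies.
- It commutes with multiplication by functions of $\lambda$.
- Locally in $\lambda$, it preserves holomorphic germs after multiplication by finitely many factors $a_p-c$ with $c\in\mathbb R$.

It is *pole-free* if no such factor is needed. If $u$ extends tamely to a larger parameter domain, so does its image under a local operator.

Lemma 14 in the appendix supplies the operators we need. Continuation of a solution of (5) along a path in $t$ is a pole-free local operator. Near $t=w_i$, a solution decomposes as
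$$\psi=f_-u_-\psi+f_+u_+\psi,\qquad f_\pm u=(t-w_i)^{\rho_\pm}(u+\cdots),\tag{6}$$
where $\rho_-=ba_i$, $\rho_+=b(Q-a_i)$, and $f_\pm,u_\pm$ are local operators.

### 3.3. Structure of the proof

Teschner's argument [T95] treats three insertions. There (5) is a hypergeometric equation, and its connection matrix relates $Z(a\pm b/2)$ at different points. With more insertions (5) is a partial differential equation. It can still be solved as an equation in $t$ for data analytic in $w$, and its monodromy then consists of differential operators of infinite order. Operator-valued monodromy of degenerate fields is familiar in physics from Verlinde loop operators, where it acts on the internal momenta of conformal blocks [AGGTV, DGOT, ILT].

Suppose we know one of the two components (6) at each point. Modulo known terms, the solution is then an eigenvector of every local monodromy. The product of these monodromies is a scalar, fixed by the behaviour at infinity. Comparing the two scalars determines the solution, up to a sine of the total charge.

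Section 4 turns this into shift equations. Section 5 iterates them and counts the poles. Section 6 contains the probabilistic estimates.

## 4. Shift equations for all correlation functions

### 4.1. Fusion identities

Starting from $t'=\bar t$ near an arc, rotate the pair about its midpoint by $\pm\pi/2$. Let $\Psi^\pm$ be the resulting continuations of $\Psi$, viewed as functions of two real points.

**Lemma 9.** *The following hold whenever the correlation functions involved have parameters in $\mathcal O$. At a boundary insertion,*
$$u_-\psi=Z(a-\tfrac b2),\qquad u_+\psi=C_\partial Z(a+\tfrac b2).\tag{7}$$
*At a bulk insertion $z$, with primes referring to the equation in $t'$ at $\bar z$,*
$$\Psi=f_-f_-'Z(a-\tfrac b2)+C_{\mathbb H}\,f_+f_+'Z(a+\tfrac b2).\tag{8}$$
*On each arc, with $f_+$ taken at $t=t'$,*
$$\Psi^\pm=e^{\mp i\pi b^2/4}\,\Phi+k_\pm f_+Z,\tag{9}$$
*where $k_\pm$ are linear combinations of $\mu(\sigma)$ and $\mu(\sigma')$ with constant coefficients.*

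*Proof.* By Proposition 6 it suffices to treat an open set of real parameters. For (7), compare (6) with Proposition 8(i), where $0<\theta<1$.

For (8), decompose $\Psi$ at $t=z$. For generic $\theta$ the equation in $t'$ holds for each of the two components separately. Their leading coefficients $u_\pm\Psi$ solve (5) in $t'$, with $\Delta(a)$ at $z$ replaced by
$$\Delta(a)+\Delta(-b/2)+\rho_\pm=\Delta(a\pm b/2).$$
Decomposing again at $t'=\bar z$ gives four terms. When $t$ turns around $z$ with $t'=\bar t$, the two mixed terms are multiplied by $e^{\pm2\pi i\theta}$, while $\Psi$ is unchanged. So they vanish. Proposition 8(ii) identifies the other two.

For (9), put $\xi=t-t'$. By Lemma 14(c), $\Psi$ and $\Phi$ have convergent expansions in $\xi$. Proposition 8(iii) gives all their terms up to relative order $\xi^\theta$. The terms $U_0+U_1\tau$ and $c_0Z\tau\ln|\tau|$ cancel in $\Psi^\pm-e^{\mp i\pi b^2/4}\Phi$. What remains is a solution of size $O(|\xi|^{\rho_+})$ with leading coefficient $k_\pm Z$. Apply Lemma 14(c) again. ∎

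### 4.2. The shift equations

Let $d_p=b/\nu_p$, and let $e_p$ be the unit vector of the charge $a_p$.

**Theorem 10** (Shift equations). *For each sign vector $\epsilon$ and each insertion $p$, there are local operators $\mathcal R_0,\mathcal R_q$ such that*
$$\sin\big(\pi b(s^\epsilon-b)\big)\,E_p\,Z(\lambda-\epsilon_pd_pe_p)=\mathcal R_0Z(\lambda)+\sum_q\mathcal R_qZ(\lambda+\epsilon_qd_qe_q)\tag{10}$$
*whenever all the points $\lambda\pm d_qe_q$ lie in $\mathcal O$. Here $E_p=\prod_{\pm,\pm}\sin\pi b(a_j\pm\sigma_{j-1}\pm\sigma_j)$ if $p=x_j$ and $\epsilon_p=-$, and $E_p=1$ otherwise.*

*Proof.* Assume first that all $\sigma_j+b/2$ also satisfy (1), and define $\Phi$ with $\sigma'=\sigma+b/2$. This extra assumption is removed at the end by analytic continuation, since (10) involves only the labels $\sigma_j$.

Write $\equiv$ for equality modulo expressions of the form of the right side of (10). This class of expressions is stable under local operators.

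• **Step 1: monodromy.** Apply Lemma 14(a) in $t$ and then in $t'$. It shows that a solution of both equations extends to any product of two disjoint disks free of the $w_i$.

Hence the fundamental group of unordered pairs of distinct points in $\mathbb C\setminus\{w_i\}$ acts on solutions by local operators. Take as base point $\{t_0,\bar t_0\}$, with $t_0$ just above an arc. An element $g$ of this group multiplies the function
$$\big(-(t-t')^2\big)^{-b^2/4}\prod_i\big((t-w_i)(t'-w_i)\big)^{ba_i^{\epsilon_i}}$$
by a scalar $\chi(g)$. Call $g$ *good* if $g\Psi\equiv\chi(g)\Psi$. The good elements form a subgroup.

• **Step 2: three kinds of good loops.** By (9), $\Psi^+\equiv e^{-i\pi b^2/2}\Psi^-$. So the half twist $B$ that exchanges $t_0$ and $\bar t_0$ is good.

Next consider a loop of $t$ around $z_k$ inside $\mathbb H$. Motions of $t$ in $\mathbb H$ commute with motions of $t'$ in the lower half-plane. We may therefore bring both points near $z_k,\bar z_k$ while keeping $t'=\bar t$. In (8), the term with index $\epsilon_k$ is $\equiv0$. The other term has exponent $ba_k^{\epsilon_k}$ in each variable. So this loop is good, and so is the loop of $t'$ around $\bar z_k$.

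Finally consider a loop of $t$ around $x_j$, approached from above. Bring both points just to the right of $x_j$, each through its own half-plane. There $\Psi\equiv\mathrm{const}\cdot\Phi$ by (9).

Apply (7) first to $t$ and then to $t'$. It shows that the component of $\Phi$ with index $\epsilon_j$ at $t=x_j$ is obtained by local operators from $Z(\lambda)$ and $Z(\lambda+\epsilon_jbe_j)$. This component is thus $\equiv0$. The other has exponent $ba_j^{\epsilon_j}$, so the loop is good.

• **Step 3: the loop at infinity.** Conjugation by $B$ turns the loops of $t'$ around the $\bar z_k$ into loops of $t$ around them. The element $B^2$ is a loop of $t$ around $t'$. Together with the loops of Step 2, these generate all loops of $t$ with $t'$ fixed. Hence a large circle in $t$ is good, with
$$\chi=\exp2\pi i\Big(b\sum_ia_i^{\epsilon_i}-\frac{b^2}2\Big).$$

Möbius covariance persists under continuation. Use it with a map sending $\infty$ to an interior point of an arc. It shows that $\Psi$ is $t^{-2\Delta(-b/2)}=t^{bQ+b^2/2}$ times a function holomorphic at $t=\infty$. Comparing the two multipliers gives
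$$\sin\big(\pi b(s^\epsilon-b)\big)\Psi\equiv0 .$$

• **Step 4: conclusion.** If $p$ is a bulk point, extract $Z(\lambda-\epsilon_pd_pe_p)$ from $\Psi$ by (8). If $p=x_j$, pass to $\Phi$ by (9) and apply $u_{-\epsilon_j}$ twice. When $\epsilon_j=-$, this produces two factors $C_\partial$, whose sines multiply to $\pm E_p$. The Gamma factors depend on a single charge and are absorbed into the operators. ∎

## 5. Proof of the main theorem

### 5.1. Meromorphic continuation

**Proposition 11.** *For every system, $Z$ extends to a tame function on the whole parameter space. If $M\geq1$, each polar hyperplane is a level set of one of the functions*
$$\text{(G) }\ s^\epsilon,\qquad\text{(L) }\ a_j\pm\sigma_{j-1}\pm\sigma_j,\qquad\text{(S) }\ a_p .$$

*Proof.*

• **Step 1: the charges.** Keep the labels in the strip (1) and fix $R>0$. We build a box inside $\mathcal O$, after adding auxiliary bulk insertions.

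Let the original charges range over
$$\operatorname{Re}a_p\in(-\Lambda-3,-\Lambda),\qquad|\operatorname{Im}a_p|<R,$$
with $\Lambda$ large. Let the real parts of the auxiliary charges range over an interval of length greater than $b$ with closure in $(0,Q/2)$. Such an interval exists because $b<Q/2$. With enough auxiliary points we have $\operatorname{Re}s>0$. If their imaginary parts are small, the resulting box lies in $\mathcal O$. Its real side in direction $q$ is longer than $2d_q$.

Suppose that $Z$ has been extended tamely to a box $\mathcal B$ containing this one. Equation (10) holds on the central part
$$\{\lambda:\ \lambda\pm d_qe_q\in\mathcal B\text{ for all }q\},$$
by the identity theorem. Fix $p$ and $\epsilon_p$. For each choice of the other signs, (10) extends $Z(\lambda-\epsilon_pd_pe_p)$ tamely to the box
$$\{\lambda\in\mathcal B:\ \lambda+\epsilon_qd_qe_q\in\mathcal B\text{ for all }q\}.$$
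These boxes all contain the central part, so the extensions agree. Since the sides are longer than $2d_q$, their union is $\{\lambda\in\mathcal B:\lambda+\epsilon_pd_pe_p\in\mathcal B\}$. Thus $\mathcal B$ can be lengthened by $d_p$ in the direction $-\epsilon_pe_p$.

Iterating, we extend $Z$ to all real parts of the charges. The extension agrees with $Z$ on the part of $\mathcal O$ that it covers, since that part is connected. Now set the auxiliary charges to zero, which is allowed because this subspace meets $\mathcal O$, and let $R\to\infty$. We have divided only by functions whose zeros are of types (G), (L) or (S).

• **Step 2: the labels.** Let $M\ge1$. Put a degenerate insertion on the arc from $x_j$ to $x_{j+1}$, with label $\sigma_j$ on its left and $\sigma_j\pm b/2$ on its right.

The arc may contain $\infty$. By covariance, $|t|^{2\Delta(-b/2)}\psi$ is analytic there, so crossing $\infty$ amounts to continuing along a large half-circle, up to a constant phase.

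Reconstruct $\psi$ from its two components at $x_{j+1}$ by (6) and (7). Continue it to $x_j$ and apply $u_-$. This gives
$$Z\big(a-\tfrac b2e_j,\ \sigma_j\pm\tfrac b2\big)=\mathcal R\,Z\big(a-\tfrac b2e_{j+1},\ \sigma_j\big)+\mathcal R'Z\big(a+\tfrac b2e_{j+1},\ \sigma_j\big)$$
with local operators $\mathcal R,\mathcal R'$. The identity holds on an open set of parameters, because the strip (1) has width $1/(2b)>b/2$. It extends $Z$ step by step to all $\sigma_j\in\mathbb C$, and it creates only poles of the stated types.

The case $M=0$ follows by setting $a_1=0$ in the case $M=1$. ∎

The functions $\psi,\Psi,\Phi$ are restrictions of correlation functions to subspaces that meet $\mathcal O$, so they too are tame everywhere.

Covariance, Proposition 7 and Lemma 9 now hold for every system and all parameters. To see this, add bulk points until the identity makes sense on an open set, continue it, and set the added charges to zero. The proof of Theorem 10 then gives (10) for every system, as an identity of tame functions.

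### 5.2. The local poles

We shall often bound the order of a pole by passing to a larger system. The order of a restriction along a hyperplane $H$ is at most the sum of the orders along the hyperplanes whose trace is $H$.

**Lemma 12.** *There is no pole along a level set of a bulk charge. If $M\ge2$, there is none along a level set of a boundary charge, and the order along*
$$Q-a_j\pm\sigma_{j-1}\pm\sigma_j=c$$
*is at most $m(c)$.*

*Proof.* In each case let $o(c)$ be the largest order along a hyperplane of the given kind and level $c$, over all the systems concerned. A zero counts as a negative order.

When we add bulk points or a degenerate insertion, a hyperplane of one of these kinds is the trace of exactly one hyperplane from Proposition 11. So $o(c)$ also bounds the orders of $\psi$ and $\Psi$.

With enough additional bulk points, the hyperplanes $a_p=c$ with $c<Q/2$ meet $\mathcal O$. So do the hyperplanes $Q-a_j\pm\sigma_{j-1}\pm\sigma_j=c$ with $c>Q/2$. In these ranges $o(c)\le0$.

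• *Boundary insertions.* The operator $u_+/\Gamma(-\theta)$ is pole-free by Lemma 14(b). Hence (7) reads
$$\Gamma(1-2ba)\prod_\pm\sin\pi b(a+\eta\sigma'\pm\sigma_L)\ \cdot\ Z\big(a+\tfrac b2,\ \sigma'+\eta\tfrac b2\big)=\mathcal R\psi,\tag{11}$$
with $\mathcal R$ pole-free. For level sets of $a$, this gives $o(c+b/2)\le o(c)$. So they are never polar.

Now let $h$ be the value of $Q-a_j-\eta\sigma_j\pm\sigma_{j-1}$ at the argument of $Z$ in (11). Its value for $\psi$ is $h+b$, and the corresponding sine is $\sin\pi bh$. Therefore
$$o(c)\le o(c+b)+\mathbf 1_{\{bc\in\mathbb Z\}} .$$
For $c\le Q/2<1/b$, the condition $bc\in\mathbb Z$ means $c\in-b^{-1}\mathbb N$. On the other hand,
$$m(c)=m(c+b)+\mathbf 1_{\{c\in-b^{-1}\mathbb N\}}.\tag{12}$$
Induction gives $o(c)\le m(c)$.

• *Bulk insertions.* By (8), the function $u_+\Psi/\Gamma(-\theta)$ has the single exponent $\rho_+$ at $t'=\bar z$. Its leading coefficient is therefore a Cauchy integral. It follows that
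$$\frac{\Gamma(1-2ba)}{\Gamma(2ba)\Gamma(1+\theta)}\,Z\big(a+\tfrac b2\big)=\mathcal R\Psi$$
with $\mathcal R$ pole-free. For $c>0$, and with $\mathbb N^*=\{1,2,\dots\}$, we obtain
$$o(c+\tfrac b2)\le o(c)+\mathbf 1_{\{2c\in Q+b^{-1}\mathbb N^*\}}-\mathbf 1_{\{2c\in b^{-1}\mathbb N^*\}} .$$
Iterate from a starting point in $[\frac1{2b},\frac Q2)$. Each term $+1$, occurring at some $c$, is preceded by a term $-1$ at $c-b/2$. Hence $o\le0$ everywhere. ∎

### 5.3. The global poles

Put $T=(n-2)Q/2$, so that $s^\epsilon+s^{-\epsilon}=2T$.

**Lemma 13.** *The order along $s^\epsilon=c$ is at most $m(c)+m(2T-c)$.*

*Proof.* We first show that there is no pole for $0<c<2T$.

We have $s^\epsilon=T-\sum\epsilon_p\nu_p\ell_p$. The Seiberg bounds read $\ell_p>0$ and $\sum\nu_p\ell_p<T$. Under these bounds, $s^\epsilon$ takes every value in $(0,2T)$ if $\epsilon$ is not constant, and every value in $(0,T)$ if all signs are $+$. Such hyperplanes meet $\mathcal O$.

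Up to replacing $\epsilon$ by $-\epsilon$, the remaining case is $s=c$ with $T\le c<2T$. Add $J$ bulk points, so that $T$ becomes $T'=T+JQ$, and choose $J$ with $T'>c$. The hyperplanes whose trace is $\{s=c\}$ are indexed by the signs at the new points. With $k$ minus signs, the level is $c+2kQ$. This lies in $(0,T')$ if $k=0$, and in $(0,2T')$ otherwise. None of these hyperplanes is polar, so $\{s=c\}$ is not polar.

Now let $o(c)$ be the order along $s^\epsilon=c$. If $s^\epsilon$ equals $c$ at the argument of $Z$ on the left of (10), it equals $c+b$ or $c+2b$ at the arguments on the right. The sine is $\sin\pi bc$. Thus
$$o(c)\le\max\big(o(c+b),o(c+2b)\big)+\mathbf 1_{\{bc\in\mathbb Z\}} .$$
Since $2T\ge Q>2b$, induction and (12) give $o(c)\le m(c)$ for $c\le0$. For $c\ge2T$, use $-\epsilon$. ∎

### 5.4. Putting things together

For $M\ge2$, Proposition 11 and Lemmas 12 and 13 show that the tame function $\widehat Z$ has no polar hyperplane. It is therefore holomorphic everywhere.

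For $M=1$, the types of the poles are given by Proposition 11, and those of type (G) are bounded by Lemma 13. The orders along the others follow from Lemma 12 for $M=2$, by restriction to $a_2=0$ and $\sigma_1=\sigma_0$. This proves (2).

Let $M=0$. Restriction from $M=1$ and Lemma 13 show that $\widehat Z$ can have poles only at values of $\sigma$ with $Q\pm2\sigma\le0$. So $\widehat Z$ is holomorphic for $|\operatorname{Re}\sigma|<Q/2$.

Let $\Phi_\pm$ be the function $\Phi$ with $\sigma'=\sigma\pm b/2$. By (9) and Proposition 8(iii),
$$\Phi_+-\Phi_-=\mathrm{const}\cdot\sin(2\pi b\sigma)\,f_+Z(\sigma).$$
Move $t$ along the boundary, through $\infty$, until it meets $t'$ from the other side. The shrinking arc now has label $\sigma$, and the rest of the boundary has label $\sigma\pm b/2$.

Extract the leading non-analytic coefficient, which is that of $\tau^{\theta/2}$, or of $\tau\ln\tau$ if $\gamma=\sqrt2$. This is a pole-free operation, since $\theta=1+2b^2$ does not depend on $\lambda$. By Proposition 8(iii), the coefficient for $\Phi_\pm$ is
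$$\pm\, c_b\sin(2\pi b\sigma)\,Z(\sigma\pm b/2)$$
with a constant $c_b\ne0$. Subtracting and cancelling the sine gives
$$Z(\sigma+\tfrac b2)+Z(\sigma-\tfrac b2)=\mathcal R\,Z(\sigma),$$
with $\mathcal R$ pole-free. The strip of holomorphy has width $Q>b$, so this recursion makes $\widehat Z$ entire in $\sigma$. Theorem 1 is proved. ∎

## 6. Some technical estimates

### 6.1. Proof of Proposition 6

• **Step 1: complex parameters.** We adapt the telescoping argument of [KRV, H18]. By dilation, assume that all insertions lie in the unit disk.

For $\mathbf r\in\mathbb N^{N+M}$, define $Z_{\mathbf r}$ as follows. Replace the vertex operator at $p$ by the normalized exponential of the circle or semicircle average of radius $r_0e^{-r_p}$, and remove the corresponding disk from the potential. Then $Z_{\mathbf r}$ is holomorphic in $\lambda$, and for real charges it converges to $Z$.

Apply Girsanov's theorem to the real parts of the charges. The imaginary parts leave Wick exponentials $\mathcal E_{p,r_p}$ with
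$$|\mathcal E_{p,r_p}|\le Ce^{\nu_p(\operatorname{Im}a_p)^2r_p}.$$
Each of these is a martingale in $r_p$, whose increments are independent of the field outside the current disk.

Take the mixed difference of $Z_{\mathbf r}$ in all the indices with $r_p\geq1$. Up to a bounded factor, it equals
$$\int e^{sc}\,\mathbb E\Big[\prod_p\mathcal E_{p,r_p}\ e^{-V(\text{outside})}\prod_{p:\,r_p\ge1}\big(e^{-V(S_p)}-1\big)\Big]dc .$$
Here $S_p$ is the annulus between two consecutive radii, and "outside" is the complement of the larger disks.

For $\lambda\in\mathcal O$, choose weights $\omega_p>0$ with
$$\sum_p\omega_p<1,\qquad(\operatorname{Im}a_p)^2<\omega_p\,b\min(\ell_p,\ell_p^2).$$
Let $q_p=\min(1,\ell_p)$, so that $\zeta_{\operatorname{Re}a_p}(q_p)\ge b\min(\ell_p,\ell_p^2)$. Since $\operatorname{Re}V(S_p)\ge0$,
$$|e^{-V(S_p)}-1|\le C\big(e^{\nu_pbc}\|S_p\|\big)^{\omega_pq_p}.$$
Apply Hölder's inequality with exponents $1/\omega_p$, and then Lemma 4. The mixed differences decay exponentially in $\sum r_p$, locally uniformly in $\lambda$, $\gamma$ and the positions. So $Z$ is holomorphic on $\mathcal O$ and continuous in the positions.

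The chaos masses are continuous in probability in $\gamma$. This is classical for $L$ and for $A$ away from the boundary. The area of a thin boundary strip is uniformly small, by the Whitney decomposition of [H23]. This gives continuity in $\gamma$.

• **Step 2: analyticity in the positions, for large charges.** Choose a real point whose distances to the insertions are distinct. Add one bulk insertion closer to it than all the others, and one farther. It suffices to treat this larger system. In this step all parameters are real, and all charges lie in $(Q/4,Q/2)$.

We use reflection positivity, as in [K]. Suppose the unit semicircle separates the insertions into two groups, each containing a bulk point. The law of $X$ is invariant under $y\mapsto1/\bar y$. Its restrictions to the two sides are conditionally independent given its trace on the semicircle.

Let $\mathcal X,\mathcal Y$ be configurations in the half-disk with the same labels near $-1$ and the same labels near $1$. Let $[\mathcal X,\mathcal Y]$ be the correlation function of $\mathcal X$ together with the inverted copy of $\mathcal Y$, including the Jacobian factors. It is the scalar product in $L^2(e^{-Qc}dc\otimes\mathbb P)$ of two conditional expectations. These have finite norm, because each group, when doubled, satisfies (1).

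Let $\mathcal X_u$ be $\mathcal X$ dilated by $e^{-u}$ and weighted by $e^{-u\sum\Delta_i}$. By covariance, $[\mathcal X_u,\mathcal Y_{u'}]$ depends only on $u+u'$. Thus
$$k_\pm(u+u')=[\mathcal X_u\pm\mathcal Y_u,\ \mathcal X_{u'}\pm\mathcal Y_{u'}]$$
are continuous positive definite kernels near $0$.

By Widder's theorem [W, Chapter VI, §21], such functions are Laplace transforms of positive measures. So they are holomorphic in a vertical strip, with $|k_\pm(u)|\le k_\pm(\operatorname{Re}u)$. By polarization, $Z$ extends holomorphically along the flow that dilates the inner group, with bounds locally uniform in the configuration.

By covariance, the same holds for every geodesic separating the two groups, and every hyperbolic flow with axis perpendicular to it. The generators of these flows fill an open subset of $\mathfrak{sl}_2(\mathbb R)$. The flows that move all points together are covered by covariance itself.

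Apply this to the nested groups cut out by semicircles around the chosen real point. Differences of the resulting vector fields move a single point arbitrarily. Hence these fields span the tangent space of the configuration space.

A bounded function that is holomorphic along an analytic vector field has its analytic wave front set in the annihilator of that field [Hö, Theorems 8.5.1 and 8.6.1]. The analytic wave front set of $Z$ is therefore empty, and $Z$ is real analytic. Compare [DH].

• **Step 3: all parameters.** Expand $Z$ in Chebyshev polynomials on a small closed cube of configurations. The coefficients $c_{\mathbf m}(\lambda)$ are holomorphic and locally uniformly bounded on $\mathcal O$.

For each $\lambda$ as in Step 2 they decay exponentially in $|\mathbf m|$. By Baire's theorem, the decay is uniform on some real cube of parameters. Apply the two-constants theorem to the plurisubharmonic functions $|\mathbf m|^{-1}\ln|c_{\mathbf m}|$. It gives uniform exponential decay on each compact subset of the connected set $\mathcal O$. The series therefore converges in a complex neighbourhood of the cube. ∎

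### 6.2. Proof of Proposition 7

For $\psi$ and $\Phi$, Theorem 5 covers $\gamma\ne\sqrt2$. The equation passes to the limit $\gamma\to\sqrt2$ in the sense of distributions, by the continuity in Proposition 6.

The bulk equation appears in [R] without bulk potential, and is indicated in [WX]. We include a proof. By symmetry it suffices to treat the variable $t$.

By Proposition 6, after adding bulk points, we may assume that the parameters are real, the boundary charges negative, and the bulk charges less than $1/(4b)$. Let $f$ denote the density $F^2$ in the bulk and $\mu_\partial F$ on the boundary. Then $f$ is locally $W^{1,1}$, and its second derivative in $t$ is locally integrable.

Put $v(y)=1/(t-y)$ and $H=\sum_ia_iv(w_i)$, where the sum includes $\bar t$. Define
$$h_k=v(y)^k+v(\bar y)^k,\qquad v\cdot\nabla=v(y)\partial_y+v(\bar y)\partial_{\bar y}\qquad(y\in\mathbb H),$$
$$h_k=v(y)^k,\qquad v\cdot\nabla=v(y)\partial_y\qquad(y\in\mathbb R).$$

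Multiply area and length by smooth cutoffs $\chi$, compactly supported in $\mathbb H$ and in $\mathbb R$ respectively. Call the resulting potential $V_\chi$. By dilation, assume that the supports and the insertions lie in the unit disk. Mollify the field and fix $c$.

The identity $v(y)-v(y')=(y-y')v(y)v(y')$ gives
$$\mathcal DK=0,\qquad\partial_t\ln K=bH,\qquad\partial_t\ln f=b^2h_1,$$
$$\Big(\sum_iv(w_i)\partial_{w_i}+v\cdot\nabla\Big)\ln f=-2bHh_1-b^2h_2 .$$
Consequently
$$\mathcal D(Ke^{-V_\chi})=Ke^{-V_\chi}\Big\{b^2V_\chi(h_1)^2-b^2V_\chi(h_1^2-h_2)+V_\chi(h_2+v\cdot\nabla\ln f)\Big\}.\tag{13}$$
Integration by parts in $y$ turns the last term into
$$-V(v\cdot\nabla\chi)-V_\chi(\nu b\,v\cdot\nabla X),$$
with $\nu=2$ in the bulk and $\nu=1$ on the boundary.

Now use Gaussian integration by parts, and let $G$ be the covariance. The self-contraction gives $-b^2(h_1^2-h_2)$. The two-point contraction has the symmetrized kernel
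$$-\tfrac12\nu\nu'b^2\,(v\cdot\nabla_y+v\cdot\nabla_{y'})G(y,y')\ \longrightarrow\ b^2h_1(y)h_1(y').$$
This convergence is uniform away from the diagonal, and the kernel is bounded by $C|v(y)v(y')|$. Moreover
$$e^{-V_\chi}V_\chi(|v|)^2\le V_\chi(|v|^2),$$
and the right side converges in $L^1$ because $|v|^2f$ is integrable. Since the chaos has no atoms, we may remove the mollifier. The contractions cancel the first two terms of (13). As distributions,
$$\mathcal D\big(K\,\mathbb Ee^{-V_\chi}\big)=-K\,\mathbb E\big[e^{-V_\chi}V(v\cdot\nabla\chi)\big].\tag{14}$$

It remains to remove the cutoffs. We have $v\cdot\nabla\operatorname{Im}y=O(\operatorname{Im}y)$ near $\mathbb R$, and $v=O(1/|y|)$ at infinity. For a large integer $k$, take $\chi$ to be the $k$-th power of a standard cutoff. Then
$$|v\cdot\nabla\chi|\le C\chi^{1-1/k}\mathbf 1_S,$$
where $S$ is the union of a thin open boundary strip and a neighbourhood of infinity. Hölder's inequality gives
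$$V(|v\cdot\nabla\chi|)\le CV_\chi^{1-1/k}V(S)^{1/k}.$$
As the cutoff is removed, $V(S)\to0$ almost surely. The function $e^{sc}e^{-V(D)/2}V^{1/k}$ is integrable, by Section 2.2. Integrate (14) against $e^{sc}dc$ and apply dominated convergence. This gives $\mathcal D\Psi=0$. ∎

### 6.3. Proof of Proposition 8

For structure constants, expansions like (i) and (ii) are proved in [KRV, RZ, ARSZ]. We treat the three cases together.

In case (iii), set $a=-b/2$ and $\delta=|\tau|^{1/2}$, and read the Taylor variable $\delta^2$ as $\tau$. In all cases $\theta=\theta(a)>b^2$. Put $\kappa=\nu\theta$, with $k=1$ in (i) and (ii) and $k=2$ in (iii). Then $\kappa<2k$.

Let $y_0$ be the collision point, which we place in the unit disk. Let $V_0,K_0$ refer to the merged insertion, of charge $a-b/2$. Before merging, the potential is $dV_\delta=m_\delta\,dV_0$. The Coulomb factor is $K_0$ times the power displayed in the statement, times a smooth function of $\delta^k$ that equals $1$ at $0$.

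Put $r=\min(|y-y_0|,r_0)$, with $r_0$ small. Call $y$ *outer* if $r>C_0\delta$, with $C_0$ large, and *inner* otherwise. For outer $y$,
$$m_\delta=1+\delta^km_1+O\big((\delta/r)^{2k}\big),\qquad|m_1|\le Cr^{-k},\qquad|m_\delta-1|\le\tfrac12 .\tag{15}$$

The function $\zeta_{a-b/2}$ equals $\theta$ at $q=1$, and has slope $\theta-b^2>0$ there. Fix $q>1$ close to $1$ and $\kappa'\ne k$ with
$$\kappa<\kappa'<\min\big(2k,\ \nu\zeta_{a-b/2}(q)\big).$$
For a set $S$, define
$$[S]=V(S)^q\ \text{ in case (ii)},\qquad[S]=V^{\rm area}(S)^{q/2}+V^{\rm length}(S)^q\ \text{ otherwise}.$$
By Lemma 4, the integral of $[S]$ against $e^{sc}e^{-V_0(D)/4}dc\,d\mathbb P$ is $O(r^{\kappa'})$ for an annulus of radius $r$. It is $O(\delta^{\kappa'})$ for the inner disk. The latter bound also holds for $V_\delta$, by scaling and because $\zeta_a(q)>0$. This is where we need moments of the area of order greater than $1/2$.

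• **Step 1: linearization.** Let $Y=V_\delta-V_0$, except that in cases (i) and (iii) we omit the area of the inner disk. Use $\min(1,x)\le x^{q/2}$ for the omitted area, and $\min(x,x^2)\le x^q$ for the rest of the inner disk. This gives
$$\big|e^{-V_\delta}-e^{-V_0}+Ye^{-V_0}\big|\le Ce^{-V_0^{\rm out}/2}\big([\text{inner}]_0+[\text{inner}]_\delta+Y_{\rm out}^2\big).$$
Split the outer region into dyadic annuli $S_r$, counting $\{r=r_0\}$ as one piece. For $k'\in(\kappa',2k)$, the Cauchy–Schwarz inequality and (15) give
$$Y_{\rm out}^2\le C\sum_r(\delta/r)^{k'}V_0(S_r)^2 .$$
Also $V_0(S_r)^2e^{-V_0^{\rm out}/4}\le C\min(1,[S_r])$. Hence the linearization error integrates to $O(\delta^{\kappa'})$.

• **Step 2: the linear term.** We study the measure $K_0\langle V_0(dy)\rangle$. In cases (i) and (iii), its area part gives mass $O(r^{\kappa'})$ to $S_r$, since $xe^{-x/2}\le Cx^{q/2}$.

Its main part is the length part in cases (i) and (iii), and the area part in case (ii). By Section 2.1, this is given by the correlation function with an extra charge $b$ at $y$. Let $Z^+$ be the correlation function with charge $a+b/2$ at $y_0$, which is $Z$ itself in case (iii). After decreasing $\kappa'$ if necessary,
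$$Z^y=|y-y_0|^{-\nu b(2a-b)}\big(Z^++O(|y-y_0|^{\kappa'-\kappa})\big).$$
Indeed, the two charges and their sum are all less than $Q/2$. Use $|e^{-x}-e^{-x'}|\le|x-x'|^{q'}e^{-\min(x,x')}$ with $q'$ small, and the same splitting into an inner disk and annuli. Lemma 4 bounds the result by a positive power of $|y-y_0|$.

Let $\Pi$ be the measure with density $|y-y_0|^{-\nu b(2a-b)}$ on $\{|y-y_0|<r_0\}$. It is taken with respect to $\mu_\partial\,dy$ in the boundary cases, and to $d^2y$ in the bulk case. We have shown that
$$K_0\langle V_0(dy)\rangle=Z^+\Pi+\varrho,\qquad|\varrho|(S_r)=O(r^{\kappa'}).$$
By (15), the outer part of $\varrho$ contributes a constant times $\delta^k$, plus $O(\delta^{\kappa'})$. The inner part retained in $Y$ contributes $O(\delta^{\kappa'})$, by scaling. Altogether,
$$K_0\langle1\rangle_\delta=K_0\langle1\rangle_0-Z^+\int(m_\delta-1)\,d\Pi+\mathrm{const}\cdot\delta^k+O(\delta^{\kappa'}).\tag{16}$$
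In case (iii), the constant depends neither on the sign of $\tau$ nor on $\sigma'$.

• **Step 3: the explicit integrals.** In case (i), rescale by $\delta$ and evaluate three Beta integrals. The integral in (16) is $\delta^\theta$ times
$$\frac{\Gamma(1+b^2)\Gamma(1-2ba)\Gamma(-\theta)}\pi\Big[-\mu(\sigma_L)\sin\pi b^2+\mu(\sigma')\sin\pi b(b-2a)+\mu(\sigma'+\eta\tfrac b2)\sin2\pi ba\Big],$$
up to $O(\delta)$. The bracket equals
$$\sqrt{\sin\pi b^2}\,\big(\cos2\pi b(a+\eta\sigma')-\cos2\pi b\sigma_L\big),$$
which gives $C_\partial$.

In case (ii), the mirror image of the degenerate insertion contributes a multiple of $\delta$, plus $o(\delta^{2\theta})$. The rest is $\delta^{2\theta}$ times the complex Beta integral
$$\int_{\mathbb C}\big(|y-1|^{2b^2}-|y|^{2b^2}\big)|y|^{-4ba}\,d^2y=\pi\,l(1+b^2)\,l(1-2ba)\,l(-\theta),$$
up to $O(\delta^2)$. Here the angular integration is done first.

In case (iii), we must expand $\int_{-r_0}^{r_0}\mu_\partial(y)|y^2-\tau|^{b^2}dy$. For $\gamma\ne\sqrt2$, it is an affine function of $\tau$ plus a multiple of $|\tau|^{\theta/2}$, up to $o(|\tau|^{\theta/2})$. The affine function is the same for both signs of $\tau$.

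For $\tau>0$, the middle interval contributes $I\mu(\sigma')\tau^{\theta/2}$. The two outer intervals contribute the finite part
$$2\mu(\sigma)\int_1^\infty(y^2-1)^{b^2}dy=-\frac{I\mu(\sigma)}{\cos\pi b^2}$$
times $\tau^{\theta/2}$. For $\gamma=\sqrt2$, the outer intervals give instead $\frac12\mu(\sigma)\tau\ln|\tau|$, and a multiple of $\mu(\sigma)\tau$ that depends on the sign of $\tau$. This proves (iii). ∎

## Appendix A. The BPZ equation as an equation in one variable

The following estimates are of Cauchy–Kovalevskaya–Ovsyannikov type. The charges at the points $w_i$ are arbitrary.

**Lemma 14.**

*(a) Arbitrary holomorphic Cauchy data at $t=t_0$ determine a unique germ of solution of $\mathcal D\psi=0$. It continues along every path in $\mathbb C\setminus\{w_i^0\}$, and continuation is a pole-free local operator.*

*(b) The decomposition (6) holds, with convergent series and with local operators $f_\pm,u_\pm$ whose poles lie at $\theta=\rho_+-\rho_-\in\mathbb Z$. The operator $u_+/\Gamma(-\theta)$ is pole-free, and $f_+$ has no pole for $\operatorname{Re}\theta>0$.*

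*(c) Let $a_i=-b/2$ and $\xi=t-w_i$. Every solution has the form $\xi^{\rho_-}g_1+\xi^{\rho_+}g_2$ with $g_1,g_2$ holomorphic. If $\gamma=\sqrt2$, the second term is replaced by $\xi^{\rho_+}g_2\ln\xi$. A solution of size $O(|\xi|^{\rho_+})$ equals $f_+$ applied to its leading coefficient.*

*Proof.* Consider $l$ first order operators in $w$ with bounded holomorphic coefficients. By Cauchy's estimate, their product has norm at most $(Cl/\delta)^l$ from functions on a polydisk of radius $2\delta$ to functions on the polydisk of radius $\delta$.

(a) Write the equation as $\partial_t^2\psi=P(t)\psi$, with $P$ of first order in $w$. Along a path of length $\Lambda$, the $l$-th term of the Picard series is bounded by a constant times
$$\frac{\Lambda^{2l}}{(2l)!}\Big(\frac{Cl}\delta\Big)^l .$$
The series converges for every $\Lambda$ and every small $\delta$, locally uniformly in $\lambda$. Uniqueness follows from the Taylor series in $t$.

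(b) Use the coordinates $(\xi,w)$, with $\xi=t-w_i$. After conjugation by $\xi^{b^2/2}$, the argument of (a) applies in these coordinates. It defines the solution on one fixed polydisk in $w$, for all small $\xi\ne0$.

The vector $Y=(\psi,\xi\partial_\xi\psi)$ satisfies
$$\xi\partial_\xi Y=\Big(\Theta+\sum_{k\ge1}\xi^kP_k\Big)Y .$$
Here $\Theta$ is a constant matrix with eigenvalues $\rho_\pm$. The $P_k$ are matrices of first order operators, with coefficients bounded by $C^k$.

Define formal series $S=1+\sum\xi^mS_m$ and $\tilde S=1+\sum\xi^m\tilde S_m$ by
$$(m-\operatorname{ad}\Theta)S_m=\sum_kP_kS_{m-k},\qquad(m-\operatorname{ad}\Theta)\tilde S_m=-\sum_k\tilde S_{m-k}P_k .$$
They are inverse to each other, and they conjugate the system to $\xi\partial_\xi=\Theta$.

Each coefficient is a sum over the compositions $m=k_1+\dots+k_l$. Each term contains $l$ operators $P_k$ and $l$ resolvents, taken at distinct positive integers. Its norm is therefore at most $C^m(l/\delta)^l/l!$. So both series converge for small $\xi$. At most one resolvent is singular at a time, and it has a simple pole at $\theta=\pm m$.

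Thus $Y=S\,\xi^\Theta Y_0(w)$, and diagonalizing $\Theta$ gives (6).

The column of $S$ belonging to $\rho_+$ involves only the denominators $m$ and $m+\theta$. This proves the claim on $f_+$. The row of $\tilde S$ belonging to $\rho_+$ involves only $m$ and $m-\theta$, and it computes $\theta u_+$. So $u_+$ has at most simple poles, located at $\theta\in\mathbb N$.

(c) Here $\theta=1+2b^2$ is an integer only for $\gamma=\sqrt2$. In that case, perturb $a_i$ while keeping the Cauchy data fixed. The two terms of (6) have simple poles that cancel, and their finite part has the stated form.

If a solution is $O(|\xi|^{\rho_+})$, it has no terms of lower order. Its logarithmic part, if present, has as coefficient a solution with exponent $\rho_+$ and leading coefficient zero. A series solution with exponent $\rho_+$ is determined by its leading coefficient, because $m(m+\theta)\ne0$. The last assertion follows. ∎
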